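\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PSH}{{\rm PSH}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\FS}{\omega_{\rm FS}}
\numberwithin{equation}{section}

\begin{document}

\title[Undecidability for degenerate Monge-Amp\`ere equations]{Universality and undecidability for degenerate complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nef and big line bundle on a projective manifold. We prove that no algorithm can decide whether the Monge-Amp\`ere equation in $c_1(L)$, with smooth right-hand side, has a bounded solution, nor whether $c_1(L)$ contains a semipositive form. We also construct a class in which every solution with $L^p$ density is bounded and none is continuous, and a closed semipositive big form for which continuity fails. These results come from a universality theorem, which realizes any finite system of functional equations with polynomial arguments by the quasi-psh functions of a nef and big class.
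\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $\theta$ be a smooth closed real $(1,1)$-form. When $\theta$ is K\"ahler, the equation
\begin{equation}\label{MA}
(\theta+dd^cu)^n=f\omega^n,\qquad \sup_Xu=0,
\end{equation}
was solved by Yau \cite{Yau78} for smooth positive $f$, and by Ko{\l}odziej \cite{Kol98}, with a continuous solution, for $f\in L^p$, $p>1$. Birational geometry leads to classes on the boundary of the K\"ahler cone. The solution is still bounded if $\theta$ is semipositive and big \cite{EGZ09}, and it has minimal singularities if the class is only nef and big \cite{BEGZ10}. The semipositive theory was carried over to hermitian manifolds by Guedj and Lu \cite{GL23}. Salouf \cite{Sal24}, whose paper is our starting point, extended it to unbounded solutions under the Guan-Li condition.

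Two questions run through these works. Which nef and big classes are semipositive, or at least have bounded solutions? And are bounded solutions continuous on all of $X$?

Nef line bundles need not be semipositive, as Demailly, Peternell and Schneider showed \cite{DPS94}, and a nef and big example with unbounded solutions is given in \cite{BEGZ10}. See \cite{FT18} for irrational classes on K3 surfaces. Since ampleness, nefness and bigness have algebraic characterizations, one may hope for a test that detects such examples. Our first result is that there is none.

\begin{theorem}\label{main: undecidable}
Fix a Turing machine. There is an algorithm which associates to each input of the machine a projective manifold $X$ of dimension $70$ and a nef and big line bundle $L$ on $X$, both defined over $\Qb$, such that:
\begin{enumerate}
\item if the machine runs forever, then $c_1(L)$ contains a smooth semipositive form;
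\item if the machine halts, then every positive current in $c_1(L)$ has unbounded potentials.
\end{enumerate}
Consequently, each of the following properties of a nef and big line bundle is undecidable: being semipositive; having a continuous psh metric; having a bounded solution to \eqref{MA} for smooth positive $f$.
\end{theorem}

For instance, there is a line bundle whose semipositivity is equivalent to the consistency of ZFC.

We turn to the second question. Continuity holds when $\theta$ is pulled back from a K\"ahler form on a normal variety \cite{DZ10,CC25}; see \cite{Dan26} for a hermitian version. For semipositive big forms it has recently been proved in dimension two \cite{Surf}. The general semipositive case was stated in \cite{EGZ11}, but the comparison principle used there was later restricted to the ample locus \cite{EGZ17}. The answer is negative, and a class with bounded potentials may even have no continuous potential at all.

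\begin{theorem}\label{main: continuity}
There are projective manifolds of dimension $54$, with nef and big line bundles $L$ and smooth forms $\theta\in c_1(L)$, of each of the following two kinds.
\begin{enumerate}
\item Some $\theta$-psh function is bounded, but none is continuous. Thus, for every density $f\in L^p$, $p>1$, the solution of \eqref{MA} is bounded and discontinuous.
\item The form $\theta$ is real-analytic and semipositive, and the solution of \eqref{MA} is discontinuous for some smooth positive $f$.
\end{enumerate}
\end{theorem}

We have not tried to lower the dimensions, and we prove nothing about small ones. Both theorems follow from one construction. By a \emph{system} we mean a finite family of equations
\begin{equation}\label{system}
\phi(s,q_i(s,c))=\phi(s,p_i(s,c))+\kappa\varepsilon_i,\qquad s\in[-1,1],\ c\in[0,1]^k.
\end{equation}
Here $p_i,q_i:\R^{1+k}\to\R^N$ are polynomial maps with rational coefficients, $\varepsilon_i\in\{0,1\}$, $\kappa=\log4$, and the unknown is a function $\phi:[-1,1]\times\R^N\to\R\cup\{-\infty\}$.

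\begin{theorem}\label{main: universality}
For every system there are a projective manifold $X$, a continuous injection $\iota:[-1,1]\times\R^N\to X$, and smooth forms $\theta_m$, $m\geq1$, representing nef and big line bundles, such that:
\begin{enumerate}
\item $u\circ\iota$ solves the system for every $u\in\PSH(X,\theta_m)$;
\item every solution $\phi\in\mathcal{C}_c^\infty(\R^{1+N})$ is, for $m$ large, of the form $u\circ\iota$ with $u\in\PSH(X,\theta_m)$ continuous.
\end{enumerate}
If all $\varepsilon_i$ vanish, the forms $\theta_m$ are real-analytic and semipositive.
\end{theorem}

On a flat ruled surface with infinite monodromy, quasi-psh functions are constant along real circles. We join two products of such surfaces by rational curves along the graphs of $p_i$ and $q_i$. Moving along circles in the two pieces alternately then produces the equations \eqref{system}. Finally we embed this reducible variety in a manifold where it can be contracted, and we show that potentials extend from it.

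Several ingredients have antecedents. Gluing varieties along a relation with infinite orbits is a known obstruction to semiampleness, see Keel \cite{Kee99} and Koll\'ar \cite{Kol12}. The encoding of Turing machines by piecewise affine maps is due to Moore \cite{Moo90}. Theorem \ref{main: continuity} uses the classical example of a thin set, a sequence of rapidly shrinking discs. Theorem \ref{main: universality} is in the spirit of Vakil's Murphy's law \cite{Vak06}.

Section \ref{sect: extension} contains the contraction and the extension theorem. In Section \ref{sect: universality} we prove a more precise form of Theorem \ref{main: universality}. Theorems \ref{main: undecidable} and \ref{main: continuity} are deduced in Section \ref{sect: solutions}.

\section{Quasi-plurisubharmonic functions near a contracted subvariety}\label{sect: extension}

\subsection{Definitions}
We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and write $\FS$ for Fubini-Study forms. A quasi-psh function $u$ is $\theta$-psh if $\theta+dd^cu\geq0$. Its pull-back by a holomorphic map $j$ from a connected manifold is $j^*\theta$-psh or identically $-\infty$. Continuous functions are understood to be finite.

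Let $X$ be projective and let $\theta$ represent a nef and big class. A \emph{density} is a function $f\geq0$ with $\int_Xf\omega^n=\int_X\theta^n$. The left-hand side of \eqref{MA} is the non-pluripolar product. We will use the following known facts.

\begin{theorem}\label{thm: known}
Fix $p>1$.
\begin{enumerate}
\item For each density $f\in L^p$, equation \eqref{MA} has a unique $\theta$-psh solution $u_f$, and every $\theta$-psh function is at most $u_f+O(1)$ \cite[Theorems A and B]{BEGZ10}.
\item If densities $f_j$ converge to $f$ in $L^p$, then $\|u_{f_j}-u_f\|_\infty\to0$ \cite[Theorem C]{GZ12}.
\item If $h$ is smooth, the Monge-Amp\`ere measure of $P_\theta(h)=\sup\{u\in\PSH(X,\theta):u\leq h\}$ is $f\omega^n$ for a bounded density $f$ \cite{Ber19}.
\end{enumerate}
\end{theorem}

In particular, $u_f$ is bounded if and only if some $\theta$-psh function is bounded.

\begin{lemma}\label{lem: cover}
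Let $\nu:X'\to X$ be a surjective generically finite morphism of projective manifolds. The class of $\nu^*\theta$ is nef and big. If there is a bounded $\nu^*\theta$-psh function, then there is a bounded $\theta$-psh function.
\end{lemma}

\begin{proof}
The class is nef with positive top self-intersection. For the second assertion, average the function over the fibers of $\nu$ on a Zariski open set over which $\nu$ is an unramified covering. The result is bounded and $\theta$-psh, hence extends to $X$.
\end{proof}

\subsection{Contracting a subvariety}
The next construction is a variant of the usual incidence variety.

\begin{prop}\label{prop: contraction}
Let $Y$ be a projective manifold of dimension $d$ and let $Z\subsetneq Y$ be a reduced closed subscheme of positive dimension. There are a projective manifold $X$ of dimension $2d$, morphisms $\pr:X\to Y$ and $\pi:X\to\PP$, where $\PP$ is a projective space, and a point $o\in\PP$, such that $\pr$ maps the scheme $\pi^{-1}(o)$ isomorphically onto $Z$, and every other fiber of $\pi$ has at most one point.
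\end{prop}

\begin{proof}
Choose a very ample line bundle $H$ and a section $f$ of $H^{\oplus\ell}$ whose zero scheme is $Z$. After adding zero components we may assume $\ell\geq3d+1$.

Let $\mathcal{B}\subset H^0(Y,H^{\oplus\ell})$ be the cone of sections vanishing at two distinct points. Since $H$ separates points, $\mathcal{B}$ has codimension at least $2\ell-2d$. So the closure of $\mathcal{B}+\C f$ is a cone of codimension at least $2\ell-2d-1\geq\ell+d$. A general subspace $V\subset H^0(Y,H^{\oplus\ell})$ of dimension $\ell+d$ meets this cone only at $0$. It also generates $H^{\oplus\ell}$, because $\ell\times(\ell+d)$ matrices of rank less than $\ell$ have codimension $d+1$. Set
$$X=\{(p,[t:v])\in Y\times\PP(\C\oplus V):\ tf(p)=v(p)\},\qquad o=[1:0],$$
and let $\pr,\pi$ be the two projections. Then $X$ is a $\PP^d$-bundle over $Y$, and $\pi^{-1}(o)$ is the scheme $\{f=0\}$. If $v\neq0$, then $v-tf\notin\mathcal{B}$, so the fiber over $[t:v]$ has at most one point.
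\end{proof}

In the rest of this section we identify $Z$ with $\pi^{-1}(o)$. We fix a very ample line bundle $B$ on $X$, with a Fubini-Study metric of curvature $\omega$. We call a line bundle $L$ \emph{admissible} if the global sections of $L\otimes B^{-1}$ have no common zero outside $Z$.

\begin{lemma}\label{lem: admissible}
For any line bundle $L_0$ on $X$, the bundle $L_0\otimes\pi^*\cO(A)$ is admissible for large $A$. An admissible line bundle whose restriction to $Z$ is nef is nef and big.
\end{lemma}

\begin{proof}
Put $\mathcal{F}=L_0\otimes B^{-1}$. Since $\pi$ is finite over $\PP\setminus\{o\}$, the map $\pi^*\pi_*\mathcal{F}\to\mathcal{F}$ is onto outside $Z$. By Serre's theorem, $\pi_*\mathcal{F}\otimes\cO(A)$ is globally generated for large $A$. This proves the first assertion. An admissible bundle is the product of an ample and an effective one, so it is big. It also has positive degree on every irreducible curve not contained in $Z$.
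\end{proof}

\subsection{The extension theorem}
We denote by $T_xZ$ the Zariski tangent space.

\begin{theorem}\label{thm: extension}
There is a surjective generically finite morphism $\nu:X'\to X$ from a projective manifold with the following property. Let $L$ be admissible, let $\Theta\in c_1(L)$ be smooth, and let $\Delta\geq0$ be a Lipschitz function on $X$. Assume that
$$\Theta+\Delta\omega\geq0\quad\text{on } T_xZ,\ \text{for every } x\in Z.$$
Then there is a continuous function $v$ on $X$ such that $v=0$ on $Z$, $v\circ\nu$ is smooth, and $\Theta+\Delta\omega+dd^cv\geq0$ on $X$.
\end{theorem}

\begin{proof}
{\bf Step 1.} We construct a barrier and the map $\nu$. Let $U\subset X$ be the preimage of an affine chart centered at $o$, and write $y=(y_i)$ for the map $\pi$ on $U$. Apply Lemma \ref{lem: admissible} to the trivial bundle and multiply the resulting sections by the $y_i$. We obtain finitely many algebraic sections $\sigma_j$ of $B^{-1}$ over $U$ whose common zero set is $Z$. We discard those $y_i,\sigma_j$ which vanish identically.

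Let $\mathcal{K}$ be the compact set of unit tangent vectors at points of $\{|y|\leq1\}$, and let $\mathcal{N}\subset\mathcal{K}$ consist of those tangent to $Z$. Since the $y_i$ generate the ideal of $Z$, the set $\mathcal{N}$ is the zero set of $|y|+|dy(\xi)|$. The {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR98} gives an integer $a\geq1$ and a constant $C$ such that, on $\mathcal{K}$,
\begin{equation}\label{loj}
{\rm dist}(\xi,\mathcal{N})^a\leq C(|y|+|dy(\xi)|),\qquad |y|^a\leq C\sum_j|\sigma_j|^2.
\end{equation}
The distance is taken in a real algebraic embedding of the unit tangent bundle. Set $K=2a^2+1$ and
$$g=\sum_i|y_i|^{2/K}+\sum_j|\sigma_j|^{2/K}.$$
We have $dd^c\log|\sigma_j|^2\geq\omega$, hence $dd^c|\sigma_j|^{2/K}\geq K^{-1}|\sigma_j|^{2/K}\omega$. Therefore $g$ is continuous and psh on $U$, and it vanishes on $Z$. Away from the zeros of the $y_i$ and $\sigma_j$, it satisfies, for some $c>0$,
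\begin{equation}\label{barrier}
dd^cg(\xi)\geq c|y|^{2/K-2}|dy(\xi)|^2+c|y|^{a/K},\qquad \xi\in\mathcal{K}.
\end{equation}

Take finitely many rational functions giving local equations for the divisors of the $y_i$ and $\sigma_j$ on $U$. Adjoin their $K$-th roots to the function field of $X$, and let $X'$ be a resolution of the normalization of $X$ in this extension. Each local equation becomes the $K$-th power of a regular function. Hence $g\circ\nu$ is smooth.

{\bf Step 2.} Put $\Theta'=\Theta+\Delta\omega$. The function $\xi\mapsto\Theta'(\xi)$ is Lipschitz on $\mathcal{K}$ and nonnegative on $\mathcal{N}$. By \eqref{loj},
$$\Theta'(\xi)\geq-C'(|y|+|dy(\xi)|)^{1/a}.$$
Suppose $|dy(\xi)|\leq|y|^{1/2}$. The right-hand side is then $O(|y|^{1/(2a)})$, which is negligible compared with $|y|^{a/K}$ as $y\to0$. Suppose instead $|dy(\xi)|>|y|^{1/2}$. The first term of \eqref{barrier} is then at least $c|y|^{2/K-1}$, which tends to $+\infty$. Thus, for some $r>0$,
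$$\Theta'+dd^cg\geq0\quad\text{on }\{|y|<2r\}$$
outside a hypersurface. Since $g$ is psh, the inequality holds across the hypersurface as well.

{\bf Step 3.} Let $(\tau_j)$ be a basis of sections of $L\otimes B^{-1}$, measured with a metric of curvature $\Theta-\omega$. For small $\epsilon>0$, the function
$$\psi=\log\sum_j|\tau_j|^2+\epsilon\log\frac{|y|^2}{1+|y|^2}$$
is $\Theta$-psh on $X$. It is smooth on $X\setminus Z$ and tends to $-\infty$ along $Z$. Add a constant to $\psi$ so that $\psi>g+2$ on $\{|y|=r\}$. Let $v$ be the regularized maximum of $g$ and $\psi$ on $\{|y|\leq r\}$, and let $v=\psi$ elsewhere. Then $v=g$ near $Z$, and $v$ has the required properties.
\end{proof}

\begin{remark}\label{rem: effective}
If $Y$, $Z$ and $L_0$ are given over $\Qb$, then $X$, $A$ and $\nu$ can be computed. Indeed, each choice above, namely $H$, $f$, $V$, $B$, $A$, $\sigma_j$, $a$ and the resolution, can be made among countably many objects defined over $\Qb$. The condition it must satisfy is decidable by elimination theory or, for the existence of $C$ in \eqref{loj}, by the Tarski-Seidenberg theorem. An exhaustive search therefore terminates. None of these choices depends on $\Theta$.
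\end{remark}

\section{Universality of quasi-plurisubharmonic functions}\label{sect: universality}

The next statement contains Theorem \ref{main: universality}. It also allows errors depending on the parameter $s$, which we need for Theorem \ref{main: continuity}.

\begin{theorem}\label{thm: universality}
To every system \eqref{system} one can associate a projective manifold $X$ of dimension $8k+4N+18$, a surjective generically finite morphism $\nu:X'\to X$ from a projective manifold, a morphism $S:X\to\PP^1$, a continuous injection $\iota:[-1,1]\times\R^N\to X$ with $S\circ\iota(s,x)=s$, and, for each $m\geq1$, a nef and big line bundle $L_m$ with a smooth form $\theta_m\in c_1(L_m)$, such that the following hold.
\begin{enumerate}
\item If $l\geq0$ and $u\in\PSH(X,\theta_m+lS^*\FS)$, then $u\circ\iota$ solves the system.
\item Let $\phi\in\mathcal{C}_c^\infty(\R^{1+N})$ and $\delta_i\in\mathcal{C}_c^\infty(\C)$ be real functions satisfying
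\begin{equation}\label{approx}
\phi(s,q_i(s,c))=\phi(s,p_i(s,c))+\kappa\varepsilon_i+\delta_i(s)
\end{equation}
on $[-1,1]\times[0,1]^k$. For $m\geq m_0$ there is a continuous quasi-psh function $v$ on $X$ such that $v\circ\iota=\phi$, $v\circ\nu$ is smooth, and
$$\theta_m+dd^cv\geq0\quad\text{outside } S^{-1}\Big(\bigcup_i{\rm supp}\,\delta_i\Big).$$
The integer $m_0$ depends only on $\phi$, the $\delta_i$, $k$, $N$, the number of equations, and upper bounds for the degrees of the $p_i,q_i$ and the absolute values of their coefficients.
\item If all $\varepsilon_i$ vanish, then $\theta_m$ is real-analytic and semipositive.
\item The data $X$, $\nu$, $L_m$ are defined over $\Qb$ and can be computed from the system and $m$.
\end{enumerate}
\end{theorem}

The construction uses two fixed surfaces.

\begin{lemma}\label{lem: ruled}
There is a projective surface $R=(\C\times\PP^1)/\Gamma$ over $\Qb$, where $\Gamma$ is a lattice in $\C$, with the following properties. We identify $\PP^1$ with the image of $\{0\}\times\PP^1$ in $R$.
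\begin{enumerate}
\item The form $\FS$ and the function $\eta(w)={\rm Im}\,w/(1+|w|^2)$ of the second factor descend to $R$. The resulting form $\gamma_R$ represents a line bundle.
\item Every $m\gamma_R$-psh function is constant on $\R\PP^1\subset\PP^1\subset R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be a non-torsion line bundle of degree zero on an elliptic curve $\C/\Gamma$, both over $\Qb$, and let $R=\PP(\cO\oplus G)$. As $G$ is unitary flat, $\Gamma$ acts on $\PP^1$ through a dense subgroup of a circle of rotations. Choose the coordinate $w$ so that this circle is ${\rm PSO}(2)\subset{\rm PGL}_2(\R)$, with fixed points $\pm\sqrt{-1}$. It preserves $\FS$ and $\eta$, and $\gamma_R\in c_1(\cO_R(1))$.

The lift of an $m\gamma_R$-psh function is subharmonic and bounded above on each $\C\times\{w\}$, hence constant there. It is thus an upper semicontinuous function of $w$, invariant under a dense subgroup of ${\rm PSO}(2)$. So it is invariant under ${\rm PSO}(2)$, which acts transitively on $\R\PP^1$.
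\end{proof}

\begin{lemma}\label{lem: twist}
There are a smooth projective surface $Q$, smooth rational curves $C_0,C_1\subset Q$ meeting transversally at exactly two points $P_1,P_2$, and a line bundle $M$ on $Q$, all over $\Qb$, with the following property. If $\chi\in\mathcal{C}^\infty(Q)$ equals $0$ near $P_1$ and $1$ near $P_2$, then some smooth form $\mu\in c_1(M)$ satisfies
\begin{equation}\label{twist}
\mu|_{C_\varepsilon}=-\kappa\varepsilon\,dd^c\chi|_{C_\varepsilon},\qquad \varepsilon=0,1.
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth conic $C_0$ and a transversal line $C_1$ in $\PP^2$. Choose a coordinate $t$ on $C_1$ for which the intersection points are $P_1=0$ and $P_2=\infty$. Blow up the points $t=1$ and $t=1/2$ of $C_1$, with exceptional curves $E$ and $E'$. Let $M=\cO(E-E')$, with its canonical meromorphic section $\sigma$.

The section $\sigma$ trivializes $M$ on $C_0$, and $\sigma'=\frac{2t-1}{t-1}\sigma$ trivializes it on $C_1$. The metrics defined by $|\sigma|^2=1$ on $C_0$ and $|\sigma'|^2=e^{\kappa\chi}$ on $C_1$ agree at $P_1$ and $P_2$, since $e^\kappa=4$. They extend to a smooth metric on $M$. Take for $\mu$ its curvature.
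\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: universality}]
{\bf Step 1.} We construct $X$. Number the equations by positive integers $i$, and consider
$$Y_0=\PP^1\times R^{k+1}\times R^N\times R^{k+2},\qquad Y=Y_0\times Q.$$
We write a point of $Y_0$ as $(z,a,x,\beta)$, with $a=(a_0,\dots,a_k)$ and $\beta=(\beta_*,\beta_0,\dots,\beta_k)$. Define submanifolds of $Y_0$ by
$$Y_1=\{a\in(\PP^1)^{k+1}\},\qquad Y_2=\{x\in(\PP^1)^N\},\qquad F=Y_1\cap Y_2.$$
Thus $F$ is a product of projective lines. Put $\zeta=(\zeta_0,\dots,\zeta_k)=(z,a_1,\dots,a_k)$. For $\zeta\in(\PP^1)^{k+1}$, set
$$s=\frac{2z}{1+z^2},\qquad c_j=\frac{a_j^2}{1+a_j^2}\quad(1\leq j\leq k).$$
These formulas map $(\R\PP^1)^{k+1}$ onto $[-1,1]\times[0,1]^k$. We call $\zeta$ a \emph{pole} if one of its coordinates is $\pm\sqrt{-1}$. Let $W_i,W_i'\subset F$ be the closures of the graphs
\begin{align*}
W_i&:\quad a_0=i,\quad x=p_i(s,c),\quad \beta=0,\\
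W_i'&:\quad a_0=i,\quad x=q_i(s,c),\quad \beta=(1,\zeta).
\end{align*}
They are smooth away from the poles. They are pairwise disjoint, because of the coordinates $a_0$ and $\beta_*$. Let $Z\subset Y$ be the reduced subscheme
$$Z=(Y_1\times\{P_1\})\cup(Y_2\times\{P_2\})\cup\bigcup_i(W_i\times C_0)\cup\bigcup_i(W_i'\times C_{\varepsilon_i}).$$

Proposition \ref{prop: contraction} gives a manifold $X\supset Z$ of dimension $2\dim Y=8k+4N+18$, and Theorem \ref{thm: extension} gives $\nu$. Let $\gamma$ be the sum of $\FS$ on the first factor of $Y_0$ and of the forms $\gamma_R$ on the other factors. Fix $\chi,\mu$ as in Lemma \ref{lem: twist}. If all $\varepsilon_i$ vanish, take instead $M$ trivial and $\mu=0$. Set
$$\theta_m=\pr^*(m\gamma+\mu)+A\pi^*\FS,$$
where $A=A(m)\geq0$ is chosen so that the corresponding line bundle $L_m$ is admissible.

The restriction of $L_m$ to $Z$ is nef, since $\gamma\geq0$ and $M$ has degree zero on $C_0$ and $C_1$. So $L_m$ is nef and big by Lemma \ref{lem: admissible}. Assertion (3) is clear, and (4) follows from Remark \ref{rem: effective}. Finally, let $S$ be the pull-back of the function $s$, and let
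$$\iota(s,x)=\big((z,0,x,0),P_2\big)\in Z,$$
where $z\in[-1,1]$ is determined by $s=2z/(1+z^2)$.

{\bf Step 2.} We prove (1). The forms $\pi^*\FS$ and $S^*\FS$ vanish on every submanifold of $Z$ on which $z$ is constant. Let $w=(z,a,x,\beta)\in F$ have all its coordinates in $\R\PP^1$. We apply Lemma \ref{lem: ruled} to one factor $R$ of $Y_1$ or $Y_2$ at a time. It shows that, for such points, $u(w,P_1)$ depends only on $(z,a)$, while $u(w,P_2)$ depends only on $(z,x)$.

If $\{w\}\times C_\varepsilon\subset Z$, then $u-\kappa\varepsilon\chi$ is subharmonic on this curve by \eqref{twist}. It is therefore constant, possibly $-\infty$, and
$$u(w,P_2)=u(w,P_1)+\kappa\varepsilon.$$
Given $(s,c)$, choose a real $\zeta$ above it with $z\in[-1,1]$. Let $w\in W_i$ and $w'\in W_i'$ be the corresponding points. They have the same coordinates $(z,a)$, so
\begin{align*}
u\circ\iota(s,q_i(s,c))&=u(w',P_2)=u(w',P_1)+\kappa\varepsilon_i=u(w,P_1)+\kappa\varepsilon_i\\
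&=u(w,P_2)+\kappa\varepsilon_i=u\circ\iota(s,p_i(s,c))+\kappa\varepsilon_i.
\end{align*}

{\bf Step 3.} Let $\phi,\delta_i$ be as in (2). We construct functions $\Phi_1$ on $Y_1$ and $\Phi_2$ on $Y_2$ which match along the complex varieties $W_i,W_i'$, and not only at their real points.

Extend $\phi$ to a real function in $\mathcal{C}_c^\infty(\C^{1+N})$, viewed as a smooth function on $(\PP^1)^{1+N}$. Fix $\chi_0\in\mathcal{C}^\infty(\R)$ with $\chi_0(0)=1$ and $\chi_0=0$ on $[1/8,\infty)$. On $Y_2$, set
$$\Phi_2=\chi_0\Big(\sum_{j=0}^k\eta(\zeta_j)^2\Big)\,\phi(s,x).$$
Since $\eta(\pm\sqrt{-1})=\pm1/2$, this function vanishes when $\zeta$ is near a pole. Substituting $x=p_i(s,c)$ and $x=q_i(s,c)$ in $\Phi_2$ therefore gives smooth functions $G_i(\zeta)$ and $G_i'(\zeta)$ on $(\PP^1)^{k+1}$.

By \eqref{approx}, the function
$$D_i=G_i'-G_i-\kappa\varepsilon_i-\delta_i(s)$$
vanishes on $(\R\PP^1)^{k+1}$. This submanifold is cut out transversally by the functions $\eta(\zeta_j)$. Hadamard's lemma and a partition of unity give smooth functions $g_{ij}$ on $(\PP^1)^{k+1}$ with
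$$D_i=\sum_{j=0}^k\eta(\zeta_j)g_{ij}(\zeta),\qquad \|g_{ij}\|_{\mathcal{C}^2}\leq C\|D_i\|_{\mathcal{C}^3},$$
where $C$ depends only on $k$. Choose $\lambda_i\in\mathcal{C}^\infty(\PP^1)$ equal to $1$ at $i$ and to $0$ at the other indices. On $Y_1$, set
$$\Phi_1=\sum_i\lambda_i(a_0)\Big(G_i(\zeta)+\sum_{j=0}^k\eta(\beta_j)g_{ij}(\zeta)\Big).$$
We have $\beta_j=0$ on $W_i$ and $\beta_j=\zeta_j$ on $W_i'$. Hence
\begin{equation}\label{match}
\Phi_2-\Phi_1=0\ \text{ on } W_i,\qquad \Phi_2-\Phi_1-\kappa\varepsilon_i=\delta_i(s)\ \text{ on } W_i'.
\end{equation}
Near the poles we have $\Phi_2=G_i=G_i'=0$. There, the same identities hold on the larger manifolds $\{a_0=i,\beta=0\}$ and $\{a_0=i,\beta=(1,\zeta)\}$ of $F$. So each $W_i$ or $W_i'$ is locally contained in a complex submanifold of $F$ on which the corresponding identity \eqref{match} holds.

The universal covers of $Y_1$ and $Y_2$ are products of a vector space with $F$. On them, $\gamma$, $\Phi_1$ and $\Phi_2$ are pulled back from $F$, where $\gamma$ is K\"ahler. Thus
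\begin{equation}\label{pos}
m\gamma+dd^c\Phi_1\geq0\ \text{ on } Y_1,\qquad m\gamma+dd^c\Phi_2\geq0\ \text{ on } Y_2
\end{equation}
for $m\geq m_0$. Here $m_0$ is controlled by the $\mathcal{C}^2$ norms of $\Phi_1,\Phi_2$ on $F$, and so it has the stated dependence.

{\bf Step 4.} Extend $\Phi_1,\Phi_2$ smoothly to $Y_0$. On $Y$, put
$$\Phi=\Phi_1+\chi\cdot(\Phi_2-\Phi_1),\qquad \Theta=m\gamma+\mu+dd^c\Phi.$$
We examine $\Theta$ on the Zariski tangent space of $Z$ at a point $(w,P)$.

Assume $P=P_1$. Since the varieties $W_i,W_i'$ are disjoint, $Z$ is locally contained in one manifold $Y_1\times C_\varepsilon$. Near our point we have $\chi=0$ and $\mu|_{C_\varepsilon}=0$. So $\Theta$ restricts to $m\gamma+dd^c\Phi_1$ on this manifold, which is semipositive by \eqref{pos}. The case $P=P_2$ is the same, with $Y_2$ and $\Phi_2$.

Otherwise $Z$ is locally contained in $T\times C_\varepsilon$, where $T\subset F$ is one of the submanifolds found in Step 3. By \eqref{twist}, on $T\times C_\varepsilon$ we have
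$$\Theta=m\gamma+dd^c\Phi_1+dd^c\big(\chi\cdot(\Phi_2-\Phi_1-\kappa\varepsilon)\big).$$
By \eqref{match}, the last term is either $0$ or $dd^c(\chi\,\delta_i(s))$.

It follows that $\theta_m+dd^c(\Phi\circ\pr)+\Delta\omega$ is semipositive on all Zariski tangent spaces of $Z\subset X$, where
$$\Delta=C\sum_i\big(|\delta_i|+|\nabla\delta_i|+|\nabla^2\delta_i|\big)\circ S$$
and $C$ is large. This function is Lipschitz. Let $v$ be the sum of $\Phi\circ\pr$ and of the function given by Theorem \ref{thm: extension}. Then $\theta_m+dd^cv\geq-\Delta\omega$, the function $v\circ\nu$ is smooth, and $v\circ\iota(s,x)=\Phi_2(z,0,x,0)=\phi(s,x)$. This proves (2).
\end{proof}

\section{Global regularity of solutions to Monge-Amp\`ere equations}\label{sect: solutions}

We abbreviate an equation of \eqref{system} as $p_i\to q_i$ if $\varepsilon_i=0$, and as $p_i\Rightarrow q_i$ if $\varepsilon_i=1$. The free variables will range over boxes with rational vertices, which we parametrize affinely by $[0,1]^k$.

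\subsection{Bounded solutions}
We recall the encoding of \cite{Moo90}. We may assume that the machine has alphabet $\{0,1\}$ and states $1,\dots,\ell$, where $1$ is the halting state. A configuration consists of a state $j$ and a tape $\dots\alpha_1\alpha_0\alpha_0'\alpha_1'\dots$, with the head on $\alpha_0'$. We represent it by the point
$$\Big(j,\ \sum_{i\geq0}2\alpha_i3^{-i-1},\ \sum_{i\geq0}2\alpha_i'3^{-i-1}\Big)\in\R^3.$$
An input has finitely many nonzero symbols, so it is a rational point $x_0$.

Halting configurations lie in the box $\mathcal{H}=\{1\}\times[0,1]^2$. The others lie in the disjoint \emph{working boxes} $\{j\}\times I\times I'$, where $j\geq2$ and $I,I'\in\{[0,\frac13],[\frac23,1]\}$. On a working box $j$, $\alpha_0$ and $\alpha_0'$ are fixed. One step of the machine rewrites a digit and shifts the tape, so it is given there by an affine map with rational coefficients.

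Choose a smooth compactly supported map $g:\R^3\to\R^3$ which equals these affine maps on the working boxes and vanishes on $\mathcal{H}\cup\{0\}$. Choose also $h\in\mathcal{C}_c^\infty(\R^3)$ which equals $1$ on $\mathcal{H}$ and vanishes on the working boxes and at $0$.

\begin{proof}[Proof of Theorem \ref{main: undecidable}]
To the input $x_0$ we attach the following system, with $N=5$ and $k=4$. It does not involve $s$. The variable $b$ ranges over $[0,\frac12]$ and $r$ over $[0,1]$:
\begin{align}
(x,b,r)&\to(g(x),b^2,r)&&\text{for $x$ in a working box},\label{T1}\\
(x,b,r)&\to(x_0,\tfrac12,r+b)&&\text{for } x\in\mathcal{H},\label{T2}\\
(x_0,\tfrac12,0)&\Rightarrow(x_0,\tfrac12,1).\label{T3}
\end{align}
Write $g^j$ for the iterates of $g$, and consider
$$\Xi(x,b)=\sum_{j\geq0}b^{2^j}h(g^j(x)).$$
For each $\alpha$ there is $C_\alpha$ with $\|h\circ g^j\|_{\mathcal{C}^\alpha}\leq C_\alpha^{j+1}$. So $\Xi$ is smooth for $|b|<1$. Fix $\phi\in\mathcal{C}_c^\infty(\R^6)$ equal to $\kappa(r+\Xi(x,b))$ for $|s|\leq1$, $0\leq b\leq\frac12$, $0\leq r\leq\frac32$, and $x$ in a ball containing all the boxes and their images.

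The function $\phi$ does not depend on $x_0$, and the coefficients of the system are bounded independently of $x_0$. We may thus fix one integer $m$ which serves as $m_0$ in Theorem \ref{thm: universality}(2), with $\delta_i=0$, for every input for which $\phi$ is a solution. This integer is a constant of the algorithm. On the input $x_0$, the algorithm returns $X'$ and $\nu^*L_m$. The dimension is $70$, and the bundle is nef and big by Lemma \ref{lem: cover}.

Assume that the machine runs forever. We have $\Xi(x,b)=b\,h(x)+\Xi(g(x),b^2)$, so $\phi$ satisfies \eqref{T1}. The orbit of $x_0$ stays in the working boxes, so $\Xi(x_0,\frac12)=0$. For $x\in\mathcal{H}$ we have $\Xi(x,b)=b$. Hence $\phi$ satisfies \eqref{T2} and \eqref{T3}. With $v$ as in Theorem \ref{thm: universality}(2), the form $\nu^*\theta_m+dd^c(v\circ\nu)$ is smooth and semipositive.

Assume that the machine halts after $j$ steps. Let $u\in\PSH(X,\theta_m)$ and put $U(r)=u\circ\iota(0,x_0,\frac12,r)$. We apply Theorem \ref{thm: universality}(1). Using \eqref{T1} $j$ times and then \eqref{T2}, we get
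$$U(r+2^{-2^j})=U(r),\qquad 0\leq r\leq1.$$
Hence $U(1)=U(0)$. But \eqref{T3} gives $U(1)=U(0)+\kappa$, and so $U(0)=-\infty$. Thus no $\theta_m$-psh function is bounded. By Lemma \ref{lem: cover}, no $\nu^*\theta_m$-psh function is bounded either.

By Theorem \ref{thm: known}(1), the three properties listed in the statement all hold in the first case and all fail in the second. It remains to choose a machine whose halting problem is undecidable.
\end{proof}

\subsection{Continuous solutions}
We now use the parameter $s$. Let $\mathcal{S}_+$ be the following system, with $N=k=3$, in which $t,b\in[0,\frac12]$ and $r\in[0,1]$:
\begin{equation}\label{Splus}
(t,b,r)\to(2t,b^2,r),\qquad (1,b,r)\to(s,\tfrac12,r+b^2).
\end{equation}
For $j\geq0$ set
$$s_j=2^{-j},\qquad b_j=2^{-2^j},\qquad \rho_j=s_je^{-(j+2)^3}.$$
Let $\mathbb{D}_j\subset\C$ be the closed disc of center $s_j$ and radius $\rho_j$, and let $\mathbb{D}=\{0\}\cup\bigcup_j\mathbb{D}_j$. The three lemmas below say that $\mathcal{S}_+$ constrains continuous solutions, that the constraint comes only from $s\in\mathbb{D}$, and that this set is too thin to constrain bounded $\theta$-psh functions at $s=0$.

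\begin{lemma}\label{lem: drift}
A continuous solution $\phi$ of $\mathcal{S}_+$ satisfies $\phi(0,0,\frac12,0)=\phi(0,0,\frac12,1)$.
\end{lemma}

\begin{proof}
Take $s=s_j$. Applied $j$ times, the first equation leads from $(s_j,\frac12,r)$ to $(1,b_j,r)$. The second then leads to $(s_j,\frac12,r+b_j^2)$. Repeating this $b_j^{-2}$ times gives $\phi(s_j,s_j,\frac12,0)=\phi(s_j,s_j,\frac12,1)$. Let $j\to\infty$.
\end{proof}

\begin{lemma}\label{lem: Xi}
There are a smooth function $\Xi(s,t,b)$ on $\R^2\times(-1,1)$ and a function $\delta\in\mathcal{C}_c^\infty(\C)$, supported in $\mathbb{D}$ and vanishing at $0$, such that
$$\Xi(s,2t,b^2)=\Xi(s,t,b)\ \text{ for } 0\leq t\leq\tfrac12,\qquad \Xi(s,1,b)=b^2,\qquad \Xi(s,s,\tfrac12)=\delta(s).$$
\end{lemma}

\begin{proof}
Choose smooth cut-off functions as follows. The function $\vartheta$ is supported in $(\frac34,\frac54)$ and equals $1$ on $[\frac78,\frac98]$. The function $\vartheta_1$ is supported in $(\frac7{10},\frac75)$ and equals $1$ on $[\frac34,\frac54]$. The function $\chi_1$ is supported in the unit disc of $\C$ and equals $1$ near $0$. Put $\chi^{j}(s)=\chi_1((s-s_j)/\rho_j)$ and
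$$\delta(s)=\sum_{j\geq0}b_j^2\chi^j(s)\quad(s\in\C),\qquad \Lambda(s)=\sum_{j\geq0}b_j\vartheta_1(2^js)\frac{1-\chi^j(s)}{2^js-1}\quad(s\in\R).$$
In both series the $j$-th term has $\mathcal{C}^\alpha$ norm $O(b_j\rho_j^{-\alpha-1})$. This is summable for every $\alpha$, so $\delta$ and $\Lambda$ are smooth. Define
$$\Xi(s,t,b)=\sum_{j\geq0}\vartheta(2^jt)\,b^{2^j}\big(b^{2^j}-(2^jt-1)\Lambda(s)\big).$$
The series converges locally uniformly with all its derivatives for $|b|<1$.

If $t\leq\frac12$, the term $j=0$ vanishes, and a shift of the index gives the first identity. If $t=1$, only the term $j=0$ remains, which gives the second. Finally, the supports of the functions $\vartheta_1(2^js)$ are disjoint, and $\vartheta(2^js)=1$ for real $s\in\mathbb{D}_j$. Hence
$$\Xi(s,s,\tfrac12)=\sum_j\vartheta(2^js)\,b_j\big(b_j-b_j(1-\chi^j(s))\big)=\delta(s).$$
\end{proof}

\begin{lemma}\label{lem: thin}
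Let $X$ be a projective manifold, $S:X\to\PP^1$ a nonconstant morphism, and $\theta$ a smooth closed real $(1,1)$-form. Let $v^+,v^-$ be continuous quasi-psh functions such that $v^\pm$ is $\theta$-psh outside $S^{-1}(\pm\mathbb{D})$. Then, for large $l$, there is a bounded $(\theta+lS^*\FS)$-psh function equal to $\max(v^+,v^-)$ on $S^{-1}(0)$.
\end{lemma}

\begin{proof}
The function
$$w(s)=\sum_{j\geq0}\frac1{(j+2)^3}\log\frac{|s-s_j|^2}{s_j^2(1+|s|^2)}$$
is bounded above and $\FS$-psh on $\PP^1$, and $w(0)=0$. If ${\rm Re}\,s\leq0$, each term is nonnegative. So $\max(w(s),w(-s))$ is bounded.

If ${\rm Re}\,s>0$, each term of $w(s)-w(-s)$ is negative. On $\mathbb{D}_j$, the $j$-th term of this difference is at most $2(j+2)^{-3}\log(\rho_j/s_j)=-2$. Thus $w(s)-w(-s)<-1$ in a neighborhood of each $\mathbb{D}_j$.

For $l>\sup_X|v^+-v^-|$, set
$$u=\max\big(v^++l\,w(S),\ v^-+l\,w(-S)\big).$$
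This function is bounded and quasi-psh. Near $S^{-1}(\mathbb{D}_j)$ it equals the second entry, and near $S^{-1}(-\mathbb{D}_j)$ it equals the first. Therefore $\theta+lS^*\FS+dd^cu\geq0$ outside $S^{-1}(0)$. Since $u$ is bounded, $dd^cu$ puts no mass on this divisor, and the inequality holds on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main: continuity}]
We begin with (1). Let $\mathcal{S}_-$ be the system \eqref{Splus} with $s$ replaced by $-s$ and with $r\in[3,4]$. Consider the union of $\mathcal{S}_+$, $\mathcal{S}_-$ and the two equations
\begin{equation}\label{links}
(s,\tfrac12,0)\to(-s,\tfrac12,3),\qquad (s,\tfrac12,1)\Rightarrow(-s,\tfrac12,4).
\end{equation}
This system has no continuous solution. Indeed, write $U(r)=\phi(0,0,\frac12,r)$ for such a solution. Lemma \ref{lem: drift} gives $U(0)=U(1)$, and likewise $U(3)=U(4)$. But \eqref{links} gives $U(3)=U(0)$ and $U(4)=U(1)+\kappa$.

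All points occurring in the system lie in a compact subset of $\{|b|<1\}$ on which $r\leq\frac54$ or $r\geq3$. Choose $\phi^\pm\in\mathcal{C}_c^\infty(\R^4)$ given on this set by
$$\phi^+=\begin{cases}-\kappa\,(r+\Xi(s,t,b)),&r\leq\frac54,\\0,&r\geq3,\end{cases}\qquad
\phi^-=\begin{cases}0,&r\leq\frac54,\\\kappa\,(r-3+\Xi(-s,t,b)),&r\geq3.\end{cases}$$
By Lemma \ref{lem: Xi}, both functions satisfy \eqref{approx}. The errors are multiples of $\delta(s)$ for $\phi^+$, and multiples of $\delta(-s)$ for $\phi^-$. For large $m$, Theorem \ref{thm: universality}(2) gives functions $v^\pm$ to which Lemma \ref{lem: thin} applies.

Hence, for a large integer $l$, the form $\theta=\theta_m+lS^*\FS$ admits a bounded $\theta$-psh function. It represents the nef and big bundle $L_m\otimes S^*\cO(l)$. By Theorem \ref{thm: universality}(1), no $\theta$-psh function is continuous. The assertion about \eqref{MA} follows from Theorem \ref{thm: known}(1).

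For (2) we use $\mathcal{S}_+$ alone. All $\varepsilon_i$ vanish, so $\theta_m$ is real-analytic and semipositive. After a cut-off, $\phi=\kappa(r+\Xi)$ satisfies \eqref{approx} with errors $0$ and $\kappa\delta$. Let $v^+$ be the function given by Theorem \ref{thm: universality}(2), and let $v^-=0$. Set
$$x=\iota(0,0,\tfrac12,0),\qquad x'=\iota(0,0,\tfrac12,1),\qquad \theta=\theta_m+lS^*\FS,$$
with $l$ a large integer. Lemma \ref{lem: thin} gives a bounded $\theta$-psh function $u$ with $u(x)=0$ and $u(x')=\kappa$. On the other hand, continuous $\theta$-psh functions take equal values at $x$ and $x'$, by Theorem \ref{thm: universality}(1) and Lemma \ref{lem: drift}.

Suppose that $u_f$ is continuous for every smooth positive density $f$. Then $u_f(x)=u_f(x')$ for these densities. Every bounded density is an $L^2$ limit of such, so Theorem \ref{thm: known}(2) gives the same equality for all bounded densities. By Theorem \ref{thm: known}(3), $P_\theta(h)(x)=P_\theta(h)(x')$ for every smooth $h$.

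Choose smooth functions $h_j$ decreasing to the upper semicontinuous function $u$. Since $u\leq P_\theta(h_j)\leq h_j$, we obtain $u(x)=u(x')$ in the limit. This is a contradiction.
\end{proof}

\end{document}
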